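\documentclass{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Speh}{\operatorname{Speh}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\mba}{\mathbb{A}}
\newcommand{\mbz}{\mathbb{Z}}
\newcommand{\mbc}{\mathbb{C}}
\newcommand{\mbr}{\mathbb{R}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfo}{\mathfrak{o}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\seg}[1]{\langle #1\rangle}

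\begin{document}

\title[Langlands correspondence for metaplectic covers]{The Langlands correspondence for metaplectic covers of $\GL_r$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Langlands correspondence for the $n$-fold Kazhdan--Patterson covers of $\GL_r$ over a global function field, for all $n$ and $r$ and with arbitrary ramification. Genuine cuspidal representations occur with multiplicity one. They are in bijection with the irreducible $\ell$-adic Galois representations $\sigma$ such that $s(\sigma)\dim\sigma=r$, where $s(\sigma)$ is a divisor of $n$ determined by the ramification of $\sigma$. We identify all local components and decide exactly when the Ramanujan conjecture holds. Along the way we construct the local metaplectic correspondence in positive characteristic.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
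\tableofcontents

\section{Introduction}

Over a global function field, the Langlands correspondence for $\GL_r$ is a theorem of Drinfeld and L.~Lafforgue \cite{La}. Langlands' conjectures are expected to extend to finite central covers of reductive groups; see \cite{GGW} for the history. One direction is known over function fields: V.~Lafforgue \cite[\S14]{VL} and Zhao \cite{Zh} attach Galois parameters to genuine cusp forms. Their decomposition does not say which parameters occur, with what multiplicity, or what the ramified local components are.

In this article we determine the cuspidal spectrum of the Kazhdan--Patterson covers of $\GL_r$ \cite{KP84} in Galois terms, with its multiplicities and all its local components.

The natural tool is the metaplectic correspondence. It began with Shimura \cite{Sh}, and was developed by Flicker \cite{Fl} for $r=2$ and by Flicker and Kazhdan \cite{FK86} for general $r$. Zou \cite{Z} corrected and completed the local theory, extending it to Levi subgroups and matching it with the classification of \cite{KLZ}. That local theory is our starting point. It is confined to characteristic $0$.

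We state the main result. Let $F$ be a global function field with constant field $\mathbb F_q$, let $n$ divide $q-1$, and let $\wt{G_r}(\mba)$ be an $n$-fold Kazhdan--Patterson cover of $\GL_r(\mba)$. Fix a genuine automorphic character $\wt\omega$ of finite order of its center. It defines a Hecke character $\omega(z)=\wt\omega(\bs s(z^n))$, where $\bs s$ is the standard section. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mbc$.

Let $\sigma$ be an irreducible continuous $\ell$-adic representation of the Galois group of $F$, unramified almost everywhere and with determinant of finite order. At a place $w$, write its Frobenius-semisimple Weil--Deligne representation as $\bigoplus_j\rho_{w,j}\otimes\mathrm{Sp}(l_{w,j})$ with $\rho_{w,j}$ irreducible. Let $e_{w,j}$ be the order of the character $\det\rho_{w,j}$ on $\mu_n\subset F_w^\times$, and put
\[
s(\sigma)=\operatorname{lcm}\{e_{w,j}\ :\ e_{w,j}\nmid l_{w,j}\}.
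\]
This is a divisor of $n$. It equals $1$ if the set is empty, for instance if $\sigma$ is everywhere unramified. We write $J_s=\{-\frac{s-1}2,-\frac{s-3}2,\dots,\frac{s-1}2\}$.

\begin{theorem}\label{thmmain}
There is a bijection $\sigma\mapsto\wt\pi(\sigma)$ from the set of classes of $\sigma$ as above with
\[
s(\sigma)\dim\sigma=r\quad\text{and}\quad(\det\sigma)^{s(\sigma)}=\omega
\]
onto the set of genuine cuspidal automorphic representations of $\wt{G_r}(\mba)$ with central character $\wt\omega$. Writing $s=s(\sigma)$, it has the following properties.
\begin{enumerate}
\item For almost all $w$, the Satake parameter of $\wt\pi(\sigma)_w$ consists of the numbers $\alpha q_w^{\,j}$, where $\alpha$ runs over the Frobenius eigenvalues of $\sigma$ at $w$ and $j\in J_s$.
\item $\wt\pi(\sigma)$ occurs with multiplicity one in the discrete spectrum. No other discrete representation with central character $\wt\omega$ satisfies (1).
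\item For every $w$ we have $\wt\pi(\sigma)_w=\pm\Speh(\tau_w,s)^\flat$. Here $\tau_w$ corresponds to $\sigma$ under the local Langlands correspondence, and $\flat$ is the local metaplectic correspondence of Theorem \ref{thmlocal}.
\end{enumerate}
\end{theorem}

We also obtain the following results.
\begin{itemize}
\item (\emph{cf.} Theorem \ref{thmlocal}) The local metaplectic correspondence, the transfer of test functions and the fundamental lemma hold in positive characteristic.
\item (\emph{cf.} Proposition \ref{propmult}) For $\tau$ cuspidal, the discrete representation $\Speh(\tau,s)$ comes from the cover if and only if $s(\tau)$ divides $s$.
\item (\emph{cf.} Corollary \ref{corram}) The representation $\wt\pi(\sigma)$ satisfies the Ramanujan conjecture if and only if $s(\sigma)=1$. If $\gcd(n,r)=1$, every genuine cuspidal representation satisfies it.
\end{itemize}

We explain the proof. The local theory is carried over from characteristic $0$ by close local fields \cite{Ka,De}, as Badulescu did for the Jacquet--Langlands correspondence \cite{Ba02}. This needs a Kazhdan isomorphism for the cover, and bounds on levels that are uniform in the field.

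Globally, we avoid Arthur's trace formula for covers. At one place $v$ we use an Iwahori-biinvariant function attached to a large regular cocharacter $k\lambda$, an idea of Flicker and Kazhdan \cite{FK88}. Only regular elliptic terms then survive on the geometric side. Hecke multipliers, in the spirit of \cite{LV,BLZZ}, remove each Eisenstein family whose analytic continuation misses a given Hecke eigenvalue. The other families cannot be removed. However, a convexity argument shows that their contribution is exponentially smaller in $k$ than the discrete one, and a trivial bound for truncated traces finishes the comparison. The one case that escapes is a cusp form whose eigenvalue lies in the continuous spectrum. We exclude it using poles of intertwining operators.

We end by comparing with earlier work. Over number fields, the global theorem of \cite{FK86} imposes conditions at auxiliary places, and Mezo's comparison \cite{Me} imposes coprimality conditions on $n$. The shape of Theorem \ref{thmmain} follows Badulescu's global Jacquet--Langlands correspondence \cite{Ba08}. A Kazhdan isomorphism for covers of $\mathrm{SL}_2$ is proved in \cite{Das}. We do not use shtukas for covers, and we do not compare our normalization with that of \cite{Zh}. We also do not prove that the representations of Proposition \ref{propmult} exhaust the residual spectrum.

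\section{Preliminaries}

\subsection{Notation}

In Sections 2 and 3, $F$ is a non-archimedean local field of any characteristic. It has ring of integers $\mfo$, uniformizer $\varpi$, residue characteristic $p$, and residue field of order $q\equiv1\bmod n$. Let $G=G_r=\GL_r(F)$, with center $Z$, diagonal torus $A$ and upper triangular subgroup $B$. Let $K=\GL_r(\mfo)$, with Iwahori subgroup $I$ and principal congruence subgroups $K_m$, $m\geq1$. Put $\nu=|\det|$, and let $\Delta$ be the square root of the Weyl discriminant. Induction is normalized, and $\theta_\pi$ is the character of $\pi$. A representation of a standard Levi subgroup $M$, or of its cover, \emph{has level $m$} if it has a non-zero $K_m\cap M$-fixed vector.

For a unitary cuspidal representation $\rho$, let $e(\rho)$ be the order of its central character on $\mu_n$. For real $x<y$ with $y-x\in\mbz$, let $\seg{x,y}_\rho$ be the essentially square integrable representation with cuspidal support $\rho\nu^{x+1/2},\dots,\rho\nu^{y-1/2}$. We put $\seg{x,x}_\rho=1$, and $\seg{x,y}_\rho=0$ for $y<x$. Call $\seg{x,y}_\rho$ \emph{metic} if $e(\rho)\mid y-x$, that is, if its central character is trivial on $\mu_n$. An essentially square integrable representation of $M$ is metic if all its factors are.

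An irreducible tempered representation has the form $\tau=\prod_j\seg{-l_j/2,l_j/2}_{\rho_j}$. We put
\[
s(\tau)=\operatorname{lcm}\{e(\rho_j):e(\rho_j)\nmid l_j\},
\]
and we let $\Speh(\tau,s)$ be the Langlands quotient of $\tau\nu^{(s-1)/2}\times\dots\times\tau\nu^{-(s-1)/2}$.

\subsection{Kazhdan--Patterson covering group}

Fix $c\in\mbz$ and a faithful character $\epsilon$ of $\mu_n$. Let $\wt G$ be the corresponding cover, with section $\bs s$, as in \cite[\S2.2]{Z}. Write $(\cdot,\cdot)$ for the $n$-th Hilbert symbol. We recall some facts from \cite[\S0.1]{KP84} and \cite{BLS}. For $g_1,g_2$ in different blocks of a Levi subgroup, and for $x,y$ in a maximal torus $E^\times$, the commutators in $\wt G$ are
\begin{equation}\label{eqcomm}
[g_1,g_2]=(\det g_1,\det g_2)^{1+2c},\qquad [x,y]=(\det x,\det y)^{1+2c}\,(x,y)_E^{-1}.
\end{equation}
Put $d=\gcd(n,2rc+r-1)$. The center of $\wt G$ is the preimage $\wt{Z'}$ of
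\[
Z'=\{z\in Z: z^{2rc+r-1}\in F^{\times n}\}=F^{\times n/d}.
\]
It follows that
\begin{equation}\label{eqcenter}
z\in Z',\ \det z\in F^{\times n}\quad\Longrightarrow\quad z\in F^{\times n}.
\end{equation}
The cover has a standard splitting over $K$, equal to $\bs s$ on $A\cap K$. We regard $K$ as a subgroup of $\wt G$. A genuine character $\wt\omega$ of $\wt{Z'}$ defines a character $\omega(z)=\wt\omega(\bs s(z^n))$ of $Z$, and $\omega$ is trivial on $\mu_n$. We fix such a pair.

For $x\in G$ with $x^n$ regular semisimple, put $x^*=u(x)\bs s(x)^n$. Here $u(x)=\pm1$ is the sign of \cite{KP86} and \cite[\S4]{FK86}, normalized in accordance with \cite[(3.1)]{Z}. We use the following properties.
\begin{enumerate}
\item[(S1)] The map $x\mapsto x^*$ commutes with conjugation. We have $x^*=x_1^*\cdots x_k^*$ for $x$ block diagonal, $(zx)^*=\bs s(z^n)x^*$ for $z\in Z$, and $x^*=\bs s(x^n)$ for $x\in A$. In particular $x^*$ depends only on $x^n$.
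\item[(S2)] For odd $n$ we have $u=1$. For even $n$, the sign $u(x)$ is a product of quadratic Hilbert symbols of $F$ and of the algebra $F[x]$, evaluated at fixed polynomial expressions in $x$. It is therefore defined in odd characteristic as well, and by Hilbert reciprocity it satisfies the product formula over a global field.
\end{enumerate}

\subsection{Iwahori--Hecke algebras}\label{subsechecke}

We give volume one to $K$ and to the maximal compact subgroups of $Z$ and of $Z'$. Let $\mathcal H$ (resp.\ $\wt{\mathcal H}$) be the algebra of smooth functions on $G$ (resp.\ $\wt G$) that transform by $\omega^{-1}$ (resp.\ $\wt\omega^{-1}$) and have compact support modulo the center.

Suppose that $\wt\omega$ is unramified, that is, trivial on $Z'\cap K$. For dominant $\kappa\in\mbz^r$, let $\phi_\kappa\in\mathcal H$ be supported on $ZI\varpi^\kappa I$, with value $\delta_B(\varpi^\kappa)^{1/2}/\vol(I)$ on $I\varpi^\kappa I$. Define $\wt\phi_\kappa\in\wt{\mathcal H}$ in the same way, using $\bs s(\varpi^{n\kappa})$ in place of $\varpi^\kappa$.

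By the Bernstein presentation for covers \cite{Sa,GGK}, the $I$-biinvariant subalgebras of $\wt{\mathcal H}$ and $\mathcal H$ are isomorphic. The isomorphism takes $\wt\phi_\kappa$ to $\phi_\kappa$ and is the identity on the finite Hecke algebra of $K$. In positive characteristic this also follows from Proposition \ref{propkazhdan}. We identify the two algebras, and hence the two spherical Hecke algebras. The $\phi_\kappa$ extend to commuting invertible elements $\vartheta_\kappa$, $\kappa\in\mbz^r$, with $\vartheta_{\kappa+\kappa'}=\vartheta_\kappa\vartheta_{\kappa'}$.

Let $\pi$ be an irreducible representation of either group with $\pi^I\neq0$. The generalized eigenvalues of the $\vartheta_\kappa$ on $\pi^I$ have the form $\bs x^\kappa$, for tuples $\bs x\in(\mbc^\times)^r$ that are permutations of each other. Their common multiset is the \emph{Satake parameter} $\mfc(\pi)$. Let $\mult_{\bs x}(\pi)$ be the dimension of the generalized eigenspace, with value $0$ if $\pi^I=0$. We use two standard facts.
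\begin{itemize}
\item If $\pi$ is unitary, then $\mfc(\pi)$ is stable under $x\mapsto\overline x^{-1}$. For a Levi subgroup this holds in each block.
\item If $\pi$ is spherical and $\bs x$ lists $\mfc(\pi)$ with $|x_1|\geq\dots\geq|x_r|$, then $\mult_{\bs x}(\pi)>0$, because $\pi$ is the Langlands quotient. This multiplicity is the same for both groups.
\end{itemize}

\subsection{The correspondence in characteristic $0$}

\begin{theorem}[{\cite[Theorem 26.1]{FK86}, \cite[Propositions 3.4, 3.6, 3.10, 3.16, 3.17]{Z}}]\label{thmFK}
Let $F$ have characteristic $0$.\footnote{For general $n$ and $r$, the fundamental lemma behind \cite[Theorem 26.1]{FK86} relies on \cite{Wa}.}
\begin{enumerate}
\item For each $M$ there is a bijection $\delta\mapsto\delta^\flat$ from the metic essentially square integrable representations of $M$ on which $Z$ acts by $\omega$, onto the essentially square integrable representations of $\wt M$ on which $\wt{Z'}$ acts by $\wt\omega$. It satisfies
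\begin{equation}\label{eqchar}
\Delta^M(x^n)\,\theta_{\delta^\flat}(x^*)=\frac1d\sum_{t^n=x^n}\Delta^M(t)\,\theta_\delta(t).
\end{equation}
Genuine characters vanish at the regular elements that are not of the form $\wt z x^*$ with $\wt z\in\wt{Z'}$.
\item The bijection is compatible with metaplectic tensor products, and \eqref{eqchar} is preserved by parabolic induction.
\item Let $e=e(\rho)$. The representations $\seg{t,t+e}_\rho^\flat$ are the cuspidal ones. The representation $\seg{x,x+ke}^\flat_\rho$ is attached to the segment formed by the $\seg{x+ie,x+(i+1)e}_\rho^\flat$, $0\leq i<k$.
\item If $\delta$ is unitary, then $\Ind\delta^\flat$ is irreducible and tempered.
\end{enumerate}
\end{theorem}

In (3), the representations of the cover are taken up to twists by characters of order dividing $n$. Such twists of the factors do not change a metaplectic tensor product once $\wt\omega$ is fixed \cite[Theorem 2.1]{Z}.

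\section{Local metaplectic correspondence}

\subsection{Statement}

Let $\mathcal R$ and $\wt{\mathcal R}$ be the Grothendieck groups of representations of $G$ and $\wt G$ with central characters $\omega$ and $\wt\omega$. The standard modules form a $\mbz$-basis of each. So bijections $\delta\mapsto\delta^\flat$ as in Theorem \ref{thmFK}.(1) define a linear map $\flat:\mathcal R\to\wt{\mathcal R}$ by
\begin{equation}\label{eqflat}
(\Ind\delta)^\flat=\Ind\delta^\flat\ \text{ if $\delta$ is metic},\qquad(\Ind\delta)^\flat=0\ \text{ otherwise}.
\end{equation}
We say that $f\in\mathcal H$ and $\wt f\in\wt{\mathcal H}$ \emph{match} if
\[
\Delta(t)\,O_t(f)=\Delta(t^n)\,O_{t^*}(\wt f)
\]
whenever $t^n$ is regular semisimple. Both orbital integrals are taken over $T\backslash G$, where $T$ is the centralizer of $t$.

\begin{theorem}\label{thmlocal}
In any characteristic there are bijections $\delta\mapsto\delta^\flat$ between the sets of Theorem \ref{thmFK}.(1) with the following properties.
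\begin{enumerate}
\item Every $\wt f\in\wt{\mathcal H}$ matches some $f\in\mathcal H$. For every matching pair and every $\pi\in\mathcal R$ we have $\tr\pi(f)=\tr\pi^\flat(\wt f)$.
\item If $\wt\omega$ is unramified, then corresponding spherical functions match. So do $\phi_\kappa$ and $\wt\phi_\kappa$ for $\kappa$ strictly decreasing.
\item Let $\pi=\Speh(\tau,s)\in\mathcal R$ with $\tau$ tempered. Then $\pi^\flat\neq0$ if and only if $s(\tau)\mid s$. If $\pi^\flat$ or $-\pi^\flat$ is the class of a non-zero representation, this representation is irreducible. If $s=s(\tau)=1$, then $\pi^\flat$ is irreducible and tempered.
\end{enumerate}
\end{theorem}

Property (1) determines the map $\flat$, by linear independence of characters.

The assertion about $\phi_\kappa$ is a direct computation in any characteristic. For $\kappa$ strictly decreasing, every element of $I\varpi^\kappa I$ is $I$-conjugate to an element of $\varpi^\kappa(A\cap K)$. Give $A\cap K$ volume one. The usual Jacobian calculation shows that $\Delta(t)O_t(\phi_\kappa)$ equals $1$ on $\varpi^\kappa(A\cap K)$, and vanishes off the conjugates of $Z\varpi^\kappa(A\cap K)$. The same calculation applies to $\wt\phi_\kappa$ at $t^*=\bs s(t^n)$, since $t^*$ is central in $\wt A$. Finally, $t^n$ is conjugate into $Z'\varpi^{n\kappa}(A\cap K)$ exactly when $t$ is conjugate into $Z\varpi^\kappa(A\cap K)$.

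\subsection{Transfer in characteristic $0$}

In this subsection and the next, $F$ has characteristic $0$. If $\delta$ is not metic, the right-hand side of \eqref{eqchar} vanishes, as we see by summing first over the $n$-th roots of unity in $Z(M)$. So \eqref{eqchar}, with $M=G$, holds for $\pi$ and $\pi^\flat$ for every $\pi\in\mathcal R$.

\begin{lemma}\label{lemmacrit}
The functions $f$ and $\wt f$ match if and only if $\tr\pi(f)=\tr\pi^\flat(\wt f)$ for all $\pi\in\mathcal R$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus and $T[n]$ its $n$-torsion subgroup. By \eqref{eqcenter}, the map $t\mapsto t^n$ from $Z\backslash T$ onto $Z'\backslash Z'T^n$ has degree $|T[n]|/n$. It multiplies measures locally by $d/n$. The Weyl integration formula and \eqref{eqchar} therefore give
\[
\tr\pi(f)-\tr\pi^\flat(\wt f)=\sum_T\frac1{|W_T|}\int_{Z\backslash T}\psi(t)\,\Delta(t)\,\theta_\pi(t)\,dt,
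\]
where $\psi(t)=\Delta(t)O_t(f)-\Delta(t^n)O_{t^*}(\wt f)$. This proves one implication.

Conversely, suppose that the traces agree. After a twist we may assume that $\omega$ is unitary. Then $\psi$ is bounded, and has compact support modulo $Z$ on each torus. We show that $\psi$ vanishes on the elliptic elements of each $M$, by increasing induction on $M$. Take $\pi=\Ind\delta$. By the induced character formula and the induction hypothesis, $\psi$ is orthogonal to $\Delta^M\theta_\delta$ on the elliptic set of $M$, for every square integrable $\delta$ on which $Z$ acts by $\omega$. For each central character of $M$, these functions form an orthonormal basis of the class functions on the elliptic set \cite{DKV}. Fourier inversion on $Z\backslash Z(M)$ now gives $\psi=0$.
\end{proof}

Let $\wt\omega$ be unramified. A representation induced from an essentially square integrable $\delta$ or $\delta^\flat$ is spherical exactly when $M=A$ and $\delta$ is unramified. In that case the two Satake parameters agree, by \eqref{eqchar}. So Lemma \ref{lemmacrit} gives Theorem \ref{thmlocal}.(2).

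\begin{lemma}\label{lemmalevel}
Let $\delta$ be a metic essentially square integrable representation of $M$.
\begin{enumerate}
\item If $\delta^\flat$ has level $m$, then so has $\delta$.
\item Suppose that a coset $C\subset K_1\cap M$ of $K_m\cap M$ consists of elliptic elements of $M$, and that $\int_C\theta_\delta\neq0$. Then $\delta^\flat$ has level $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be regular and topologically unipotent. The unit elements of the spherical Hecke algebras match, and their orbital integrals at $x$ and at $\bs s(x)^n$ are both positive. Hence $u(x)=1$. In particular $x^*=x^n$ for $x\in K_1$. The $n$-th power map of $K_1$ preserves the measure and $\Delta$, and it permutes the cosets of each $K_m$.

For $x\in C$, formula \eqref{eqchar} says that $\theta_{\delta^\flat}(x^n)$ is a fixed positive multiple of $\theta_\delta(x)$. Integrating over $C$ proves (2).

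We write the proof of (1) for $M=G$; the general case is identical. Integrate \eqref{eqchar} over $K_m$. We find that $\dim(\delta^\flat)^{K_m}$ is a constant multiple of
\[
\sum_T\frac1{|W_T|}\int_T\Phi(t)\,\Delta(t)\,\theta_\delta(t)\,dt.
\]
Here $\Phi(\zeta x)=\Delta(x)O_x(1_{K_m})$ for $\zeta\in T[n]$ and $x\in T$ topologically unipotent, and $\Phi=0$ elsewhere.

Up to conjugacy $\zeta$ is diagonal, and its centralizer is a Levi subgroup $L$. By parabolic descent, both $\Phi(\zeta x)$ and $\Delta(\zeta x)O_{\zeta x}(1_{\zeta K_m})$ are positive constant multiples of $\Delta^L(x)O^L_x(1_{K_m\cap L})$. Moreover, every element of $\zeta K_m$ has topologically semisimple part conjugate to $\zeta$. So $\Phi$ is the normalized orbital integral of a linear combination of the functions $1_{\zeta K_m}$. All of them act by zero on $\delta$ if $\delta^{K_m}=0$.
\end{proof}

Now fix $\wt f$. By Lemma \ref{lemmalevel}.(1), the linear form $\pi\mapsto\tr\pi^\flat(\wt f)$ is supported on finitely many Bernstein components. For an unramified character $\eta$ of $M/Z'$ we have
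\begin{equation}\label{eqtwist}
(\delta\eta^n)^\flat=\delta^\flat\eta.
\end{equation}
The map $\eta\mapsto\eta^n$ is a finite surjection onto the unramified characters of $M/Z$, since $\gcd(d,r)=1$. So the linear form is regular on unramified families. By the trace Paley--Wiener theorem \cite{BDK} it equals $\pi\mapsto\tr\pi(f)$ for some $f\in\mathcal H$. With Lemma \ref{lemmacrit}, this proves Theorem \ref{thmlocal}.(1).

\subsection{Speh representations}

We prove Theorem \ref{thmlocal}.(3) in characteristic $0$. The last assertion is Theorem \ref{thmFK}.(4). Tadi\'c's determinantal formula \cite{LM} reads
\[
\pi=\prod_j\det\big(\seg{x,y}_{\rho_j}\big)_{x\in J_s-l_j/2,\ y\in J_s+l_j/2}.
\]
The map $\flat$ replaces by zero the entries with $x\not\equiv y$ modulo $e=e(\rho_j)$. The $j$-th determinant can survive only if $J_s-l_j/2$ and $J_s+l_j/2$ meet each class modulo $e$ equally often. If $e\nmid s$, the classes that $J_s$ meets most often form a proper arc in a cycle of length $e$, and no non-trivial rotation preserves such an arc. So the condition is that $e\mid s$ or $e\mid l_j$. It holds for all $j$ exactly when $s(\tau)\mid s$, which we now assume.

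For a class $C\in\mbr/e\mbz$, the cuspidal representations $\seg{t,t+e}_\rho^\flat$ with $t\in C$ form a cuspidal line. We call them \emph{letters} and number them by consecutive integers. Up to sign, each determinant factors over the classes $C$. The diagonal entries of a factor are segments $D,D-1,\dots,D-(b-1)$ of one line. We call the factor a \emph{rectangle}, with these \emph{rows} and with \emph{top row} $D$. If $D$ is empty, the factor equals $1$ and we discard it.

The top row runs from $\max\big((J_s-l_j/2)\cap C\big)$ to $\max\big((J_s+l_j/2)\cap C\big)$. As $l_j$ grows, the first number decreases and the second increases. Hence
\begin{equation}\label{eqnested}
\text{the top rows of the rectangles on a given line are totally ordered by inclusion.}
\end{equation}
Let $\mfm$ be the multiset of all rows. In each determinant, the diagonal term is the unique one that minimizes the sum of the squares of the lengths. So the standard module attached to $\mfm$ has coefficient $\pm1$ in $\pi^\flat$. In particular $\pi^\flat\neq0$.

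The cuspidal Jacquet modules of an element of $\wt{\mathcal R}$ give a formal sum of words in the letters. A segment representation gives its letters in decreasing order \cite[Lemma 3.15]{Z}, and by the geometric lemma a product gives all shuffles. These are the same rules as for $\GL_r$. So a rectangle gives the same words as a linear Speh representation \cite{KL,LM}: the shuffles of its decreasing rows in which the $i$-th letter of each row precedes the $i$-th letter of the row above. In particular, a weakly decreasing final part of such a word uses only the top row.

Suppose that $\pm\pi^\flat$ is a representation, and let $\wt\pi$ be an irreducible constituent, with Langlands multisegment $\mfm'$. By \cite[\S7]{KLZ}, $\wt\pi$ embeds in the product of the segment representations of $\mfm'$, ordered on each line by increasing upper end. Also, a product of segment representations with the same upper end is irreducible. So $\wt\pi$ has a word whose restriction to each line is built as follows: for each upper end $y$ in increasing order, write the letters of all segments ending at $y$ in weakly decreasing order. This word must be a shuffle of words of the rectangles.

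We claim that this forces $\mfm'=\mfm$. Work on one line. Let $y$ be the largest letter, and suppose that it occurs $k$ times. The last block of the word comes from $k$ segments of $\mfm'$, so no letter occurs in it more than $k$ times. Each rectangle contributes to this block a weakly decreasing final part of its word, hence a part of its top row. The $k$ rectangles containing $y$ contribute their whole top rows. By \eqref{eqnested}, any other top row is contained in each of these $k$ rows, so it contributes nothing. Thus the segments of $\mfm'$ ending at $y$ are exactly these $k$ rows. Deleting them preserves \eqref{eqnested}, and the claim follows by induction.

So $\pm\pi^\flat$ is an integral multiple of one irreducible representation. It has a coefficient $\pm1$ in the standard basis, so the multiple is $1$.\qed

\subsection{Close local fields}

Now let $F=\mathbb F_q((\varpi))$. Let $F_i$ be the extension of the fraction field of $W(\mathbb F_q)$ generated by $\varpi_i=p^{1/i}$. Then $\mfo_{F_i}/\varpi_i^i\simeq\mfo/\varpi^i$. Fix a non-principal ultrafilter on the positive integers. In this subsection, ``almost all $i$'' refers to it.

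Let $R$ be the ring of sequences $x_i\in F_i$ with valuations bounded below, modulo equality for almost all $i$. Taking limits of Teichm\"uller digits gives a surjective ring homomorphism $\lim:R\to F$. The ring $R$ is local with residue field $F$. We call the elements of $\GL_r(R)$ \emph{bounded sequences}.

For $a,b\in R^\times$, the formula for the tame symbol gives $(a_i,b_i)=(\lim a,\lim b)$ for almost all $i$. The group $K_2(R)$ is generated by such symbols \cite{DS}. Our covers are obtained from the Steinberg extension by pushing out along the Hilbert symbol, pulling back to $\GL_r$, and twisting by $(\det,\det)^c$. So the cover of $F$ and the covers of the $F_i$ pull back to the same extension of $\GL_r(R)$.

We thus obtain a surjective homomorphism $\lim$ from the bounded sequences in $\wt G(F_i)$ to $\wt G(F)$. It respects $\mu_n$, the section $\bs s$ on $A$, and the splitting over $K$. Suppose that $x=\lim x_i$ and $x^n$ is regular semisimple. By Krasner's lemma, the factors of $F_i[x_i]$ are arbitrarily close to those of $F[x]$ in the sense of \cite{De}. So their tame symbols agree, and (S2) gives
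\begin{equation}\label{eqlimstar}
\lim x_i^*=x^*.
\end{equation}
In particular (S1) passes from the $F_i$ to $F$.

For $g\in\wt M$, let $h_g$ be the genuine analogue of the probability measure on the double coset of $g$ modulo $K_m\cap M$. It is well defined, because a pro-$p$ group has only one splitting.

\begin{proposition}\label{propkazhdan}
Fix $m$ and $M$. For almost all $i$ there is an isomorphism between the genuine Hecke algebras of level $m$ of $\wt M(F)$ and $\wt M(F_i)$, lying over Kazhdan's bijection of double cosets. If $g=\lim g_i$, it takes $h_g$ to $h_{g_i}$ for almost all $i$. The resulting transport of representations of level $m$ preserves central characters, square integrability and temperedness. It commutes with unramified twists and with parabolic induction.
\end{proposition}

\begin{proof}
We follow \cite{Ka}. A double coset over $F$ is a finite union of single cosets, and this decomposition is the limit of the corresponding decompositions over the $F_i$. So any finite set of relations among the $h_g$ holds for the $h_{g_i}$, for almost all $i$.

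The algebra is generated by the $h_k$, with $k\in K\cap M$, and finitely many $h_a$, with $a=\bs s(\varpi^\kappa)$ dominant for $M$. Indeed, $h_ah_{a'}=h_{aa'}$ and $h_kh_ah_{k'}=h_{kak'}$. The algebra is also a finite module over a finitely generated central subalgebra \cite{BD}, so it is finitely presented. For almost all $i$ we therefore get a homomorphism. It takes every $h_{kak'}$ to $h_{k_ia_ik_i'}$, with $a_i=\bs s(\varpi_i^\kappa)$. So it maps a basis to a basis, and it is an isomorphism.

Corresponding double cosets have equal volumes and carry the same matrix coefficients. This gives the assertions on central characters, growth and twists. The level $m$ vectors of a Jacquet module are obtained from those of the representation by inverting $h_a$, for $a$ strongly positive and central in the Levi subgroup. The action on them is given by the $h_g$ with $g$ positive \cite[\S7]{BK}. So Jacquet functors commute with the transport for almost all $i$. By adjunction, so does induction.
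\end{proof}

For $n=1$ this is the usual transport for $\GL_r$. We denote transported objects by a subscript $i$.

\begin{proof}[Proof of Theorem \ref{thmlocal} in characteristic $p$]
Let $\delta$ be a metic essentially square integrable representation of $M(F)$. By \cite{Ba02}, $\theta_\delta$ is a non-zero constant on the regular elliptic elements near $1$. So for some $m$ there is a coset $C$ as in Lemma \ref{lemmalevel}.(2), and we may assume that $\delta$ has level $m$. For almost all $i$, the coset $C_i$ has the same properties relative to $\delta_i$. Hence $\delta_i^\flat$ has level $m$.

The characters of $\wt{Z'}$ and $\bs s(Z(M)^n)$ on $\delta_i^\flat$ are prescribed by $\wt\omega$ and $\delta$. Only finitely many essentially square integrable representations of level $m$ have these characters. This follows from Lemma \ref{lemmalevel}.(1) and the same finiteness for $M$. So for almost all $i$ the $\delta_i^\flat$ are the transports of a single representation of $\wt M(F)$, which we call $\delta^\flat$.

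Conversely, let $\wt\delta$ be essentially square integrable of level $m$. By Lemma \ref{lemmalevel}.(1), the preimages of the $\wt\delta_i$ have level $m$, and they have a prescribed central character. So almost all of them come from a single $\delta$. Thus $\delta\mapsto\delta^\flat$ is a bijection. It satisfies \eqref{eqtwist} and Lemma \ref{lemmalevel}.(1).

There are finitely many $\delta$ of level $m$ up to unramified twist. So, for almost all $i$, the map \eqref{eqflat} commutes with the transport on all representations of level $m$ at once. This gives (3).

Given $\wt f$, the trace Paley--Wiener theorem, which holds in any characteristic \cite{BDK,HL}, again provides $f$ with $\tr\pi(f)=\tr\pi^\flat(\wt f)$ for all $\pi$. The same identity then holds over $F_i$, so $f_i$ and $\wt f_i$ match for almost all $i$. Corresponding spherical functions also match over each $F_i$. It remains to see that matching passes to $F$.

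Let $t^n$ be regular semisimple. Let $\mathcal B$ be a small ball around the characteristic polynomial of $t$, and put
\[
\psi(x)=\Delta(x)f(x)-\Delta(x^n)\wt f(x^*)
\]
if the characteristic polynomial of $x$ lies in $\mathcal B$, and $\psi(x)=0$ otherwise. Define $\psi_i$ over $F_i$ in the same way. On these sets $x$ is a polynomial in $x^n$ with bounded coefficients. So $\psi$ is locally constant with compact support, and the $\psi_i$ have uniformly bounded supports.

By \eqref{eqlimstar}, every bounded sequence satisfies $\psi_i(x_i)=\psi(\lim x_i)$ for almost all $i$. It follows that $\psi_i$ is the transport of $\psi$ for almost all $i$; otherwise we could choose points $x_i$ where the two differ. All regular orbital integrals of $\psi_i$ vanish, so $\int\psi=\int\psi_i=0$. For $\mathcal B$ small enough, $\int\psi$ is a positive multiple of $\Delta(t)O_t(f)-\Delta(t^n)O_{t^*}(\wt f)$. Hence $f$ and $\wt f$ match.

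Finally, two functions that match the same $\wt f$ have the same traces, because the characters of $\GL_r(F)$ are locally integrable \cite{Le}. This completes (1) and (2).
\end{proof}

\section{Comparison of trace formulae}

\subsection{Automorphic spectra}\label{subsecspectra}

From now on $F$ is a global function field with constant field $\mathbb F_q$, where $n\mid q-1$. The cover $\wt G(\mba)$ splits canonically over $G(F)$. Its center is the preimage of $Z'(\mba)=\mba^{\times n/d}$, and $Z'(F)=F^{\times n/d}$. Fix a unitary genuine character $\wt\omega$ of the center, trivial on $Z'(F)$, and define $\omega$ as before. Every unitary Hecke character that is trivial on $\mu_n(\mba)$ arises in this way.

A representation is \emph{discrete} if it is an irreducible summand of the $L^2$-space with unitary central character. Its \emph{parameter} is the family of its Satake parameters, taken up to finitely many places. We write $\boxplus$ for the union of parameters, and $\mfc\nu^z$ for the twist by $q_w^{-z}$ at each $w$.

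Let $X_M$ be the complex algebraic group of characters $\prod_j|\det g_j|^{z_j}$ of $M(\mba)$ that are trivial on $Z(\mba)$, or on $Z'(\mba)$ in the case of the cover. We use the following facts.
\begin{enumerate}
\item[(A1)] (\cite{MW95}, for both groups.) Let $U$ be a compact open subgroup. The space of $U$-fixed $L^2$-vectors is the sum of a finite-dimensional discrete part and finitely many \emph{families}. Each family embeds in the direct integral of the spaces $\Ind(\Sigma\chi)^U$ over the unitary $\chi\in X_M$, where $M$ is a proper Levi subgroup and $\Sigma$ is discrete. A discrete representation that is not cuspidal has the parameter of some $\Ind(\Sigma\chi)$, with $M$ proper, $\Sigma$ cuspidal and $\chi\in X_M$.
\item[(A2)] (\cite{MW89,La}.) The discrete representations of $G(\mba)$ are the $\Speh(\tau,s)$ with $\tau$ unitary cuspidal, and they have multiplicity one. Every $\tau_w$ is tempered. We write $[\tau,s]=\boxplus_{j\in J_s}\tau\nu^j$ for the parameter, and we put $s(\tau)=\operatorname{lcm}_w s(\tau_w)$.
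\item[(A3)] (\cite{JS}, \cite[Appendice B]{La}.) A parameter $\boxplus_j\tau_j\nu^{a_j}$, with $\tau_j$ unitary cuspidal and $a_j$ real, determines the pairs $(\tau_j,a_j)$. The function $L^S(z,\tau\times\tau'^\vee)$ has no zero for $\Re z\geq1$, no pole for $\Re z>1$, and a pole at $z=1$ if $\tau=\tau'$.
\end{enumerate}

The next lemma is a weak form of the global metaplectic tensor product (\emph{cf.} \cite{Ta}).

\begin{lemma}\label{lemmablocks}
\begin{enumerate}
\item Each block of the parameter of a discrete representation of $\wt M(\mba)$ is the parameter of a discrete representation of the corresponding $\wt{G_{r_j}}(\mba)$.
\item Let $\mfc_1,\mfc_2$ be parameters of cuspidal representations of $\wt{G_{r_1}}(\mba)$ and $\wt{G_{r_2}}(\mba)$, and let $M=G_{r_1}\times G_{r_2}$. Then $(\mfc_1,\mfc_2)$ is the parameter of a cuspidal representation of $\wt M(\mba)$.
\end{enumerate}
\end{lemma}

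\begin{proof}
(1) Let $\Phi\neq0$ be a form in the representation, spherical at almost all places. Choose $g'$ in the other blocks so that $g\mapsto\Phi(gg')$ is non-zero on the $j$-th block. This function is automorphic and square integrable modulo the center. At almost all places it is a Hecke eigenfunction with the required eigenvalues. The same holds for its components under the center. A given eigenvalue occurs at only finitely many points of a family, so these components lie in the discrete spectrum.

(2) Choose forms $\varphi_j$ in the two representations, spherical almost everywhere, with $\varphi_j(1)\neq0$. Let $V=\prod_w\mfo_w^\times$. Define a function $\Theta$ on $\mba^\times\times\mba^\times$, supported on $(F^\times\mba^{\times n}V)^2$, by
\[
\Theta(\alpha y^nu,\ \beta y'^nu')=\epsilon\big((u,\beta)\big)^{1+2c},\qquad\alpha,\beta\in F^\times,\ u,u'\in V.
\]
It is well defined, because the global symbol is trivial on $F^\times\times F^\times$ and on $V\times V$. Put
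\[
\Phi(g_1g_2)=\varphi_1(g_1)\varphi_2(g_2)\Theta(\det g_1,\det g_2).
\]
By \eqref{eqcomm}, $\Phi$ is left $M(F)$-invariant and is spherical at almost all places. It is non-zero and cuspidal, and $\bs s(Z(M)^n)$ acts on it by a unitary character. The Hecke operators of a block can be written using coset representatives whose determinants are $n$-th powers. So they act only on the factor $\varphi_j$. Any irreducible constituent of the space generated by $\Phi$ has the required parameter.
\end{proof}

\subsection{The geometric side}

Fix a strictly decreasing $\lambda\in\mbz^r$ of sum zero such that no proper non-empty subsum vanishes. For $r\geq2$ it suffices that only the last entry be negative and no entry be zero.

Let $a$ be an idele equal to $\varpi^{-1}$ at one place and to $1$ elsewhere. By reduction theory there is a compact set $\mathcal C$, stable under $\prod_wK_w$ on the right, such that $G(\mba)$ is the union of the sets
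\[
G(F)Z(\mba)\operatorname{diag}(a^{m_1},\dots,a^{m_r})\,\mathcal C,\qquad m_1\geq\dots\geq m_r=0.
\]
Let $\Omega_N$ be the union of those with $m_1\leq N$. On the $U$-fixed vectors of either $L^2$-space, multiplication by $1_{\Omega_N}$ is an orthogonal projection of rank $O(N^{r-1})$. These projections tend strongly to the identity.

\begin{proposition}\label{propgeom}
Let $v$ be a place where $\wt\omega$ is unramified, and let $\kappa\in\mbz^r$. For $w\neq v$ let $f_w$ and $\wt f_w$ be matching functions, equal to the spherical units for almost all $w$. Put
\[
f=\phi_{k\lambda+\kappa}\otimes\bigotimes_{w\neq v}f_w,\qquad\wt f=\wt\phi_{k\lambda+\kappa}\otimes\bigotimes_{w\neq v}\wt f_w.
\]
There is a constant $C$ such that, for all large $k$ and all $N\geq Ck$,
\[
\tr\big(1_{\Omega_N}R(f)\big)=\tr\big(1_{\Omega_N}R(\wt f)\big).
\]
\end{proposition}

\begin{proof}
The two traces are the integrals over $\Omega_N$ of the kernels
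\[
\sum_{\gamma\in Z(F)\backslash G(F)}f(x^{-1}\gamma x)\qquad\text{and}\qquad\sum_{\gamma\in Z'(F)\backslash G(F)}\wt f(x^{-1}\gamma x).
\]
Let $\gamma$ give a non-zero term in one of them. At $v$, its eigenvalues $\gamma_i$ have the distinct valuations $e(k\lambda_i+\kappa_i)+\text{const}$, with $e=1$ or $e=n$. At the other places the ratios $\gamma_i/\gamma_j$ have valuations bounded independently of $k$, and they are units outside a fixed finite set.

Suppose that the characteristic polynomial has a proper factor over $F$, with roots indexed by $J$. Then $\prod_{i\in J,\,j\notin J}\gamma_i/\gamma_j$ lies in $F^\times$ and has valuation $ekr\sum_{i\in J}\lambda_i+O(1)$ at $v$. For large $k$ this contradicts the product formula. So $\gamma$ is regular elliptic.

Next let $x=\operatorname{diag}(a^{m_i})x'$ with $x'\in\mathcal C$. The matrix $(\gamma_{ij}a^{m_j-m_i})$ has the form $zg$, where $z$ is central and $g^{\pm1}$ have adelic height $q^{O(k)}$. Taking determinants gives $|z|\leq q^{O(k)}$. By the product formula, $\gamma_{ij}\neq0$ then implies $m_j-m_i\leq O(k)$. An elliptic element lies in no proper parabolic subgroup, so $m_l-m_{l+1}=O(k)$ for every $l$. Thus both kernels are supported in $\Omega_{Ck}$ for some $C$.

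The valuations at $v$ also show that $\gamma$ is not conjugate to $z\gamma$ for any scalar $z\neq1$. So the two traces equal
\begin{equation}\label{eqell}
\sum_\gamma\vol\big(Z(\mba)T(F)\backslash T(\mba)\big)\,O_\gamma(f)\qquad\text{and}\qquad\sum_\beta\int_{Z'(\mba)T(F)\backslash G(\mba)}\wt f(x^{-1}\beta x)\,dx.
\end{equation}
Here $\gamma$ and $\beta$ run over the elliptic classes, modulo $Z(F)$ and $Z'(F)$ respectively, whose eigenvalues have distinct valuations at $v$. In each term $T=E^\times$ is the centralizer.

The term of $\beta$ vanishes unless $\beta$ commutes with $\wt T(\mba)$. By \eqref{eqcomm}, this means that $\beta^{-1}(\det\beta)^{1+2c}$ is an $n$-th power at every place of $E$. It is then an $n$-th power in $E$, since $\mu_n\subset E$. So $\beta=z\gamma^n$ with $z=(\det\beta)^{1+2c}$ and $\gamma\in E^\times$. Taking determinants shows that $z\in Z'(F)$. If $\gamma'^n=z'\gamma^n$ with $z'\in Z'(F)$, then $\gamma'\in E$, and $z'\in F^{\times n}$ by \eqref{eqcenter}. Hence $\gamma'\in Z(F)\gamma$. So $\gamma\mapsto\gamma^n$ is a bijection from the first index set onto the part of the second that can contribute.

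By (S2), the canonical lift of $\gamma^n$ is the product of the local elements $\gamma^*$. Matching and the product formula for $\Delta$ now give $O_{\gamma^n}(\wt f)=O_\gamma(f)$.

It remains to compare the volumes. Put $b=n/d$. Their ratio is the covolume of $F^\times/F^{\times b}$ in $\mba^\times/\mba^{\times b}$, where the image of the units has volume one. With $\Pic$ the Picard group of the curve, this covolume is
\[
\frac{|\Pic/b\Pic|}{|\mathbb F_q^\times/\mathbb F_q^{\times b}|\cdot|\Pic[b]|}=\frac{b\,|\Pic^0/b\Pic^0|}{b\,|\Pic^0[b]|}=1.
\]
So the two sums in \eqref{eqell} agree.
\end{proof}

\subsection{The spectral side}

Call a parameter \emph{continuous} if it is the parameter of a representation induced from a discrete representation of a proper Levi subgroup of $G(\mba)$ or of $\wt G(\mba)$.

\begin{proposition}\label{propspec}
Let $\Pi$ be a discrete representation of one of the two groups, with central character $\omega$ or $\wt\omega$. Suppose that its parameter $\mfc$ is not continuous. Let $S$ be a finite set outside which $\Pi$ and $\wt\omega$ are unramified, and put $\mfc_w=\mfc(\Pi_w)$ for $w\notin S$. Let $v\notin S$, and let $\bs x$ list $\mfc_v$ with $|x_1|\geq\dots\geq|x_r|$. Then for matching $f_S$ and $\wt f_S$ we have
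\begin{equation}\label{eqspec}
\sum_{\wt\pi}m(\wt\pi)\,\mult_{\bs x}(\wt\pi_v)\,\tr\wt\pi_S(\wt f_S)=\sum_\pi\mult_{\bs x}(\pi_v)\,\tr\pi_S(f_S).
\end{equation}
The sums run over the discrete representations, with central characters $\wt\omega$ and $\omega$, that are spherical with Satake parameter $\mfc_w$ at every $w\notin S\cup\{v\}$. The integer $m(\wt\pi)$ is the multiplicity in the discrete spectrum.
\end{proposition}

\begin{proof}
Take $U=U_S\times I_v\times\prod_{w\notin S\cup\{v\}}K_w$, with $f_S$ and $\wt f_S$ biinvariant under $U_S$. Let $\mathcal A$ be the commutative algebra generated by the $\vartheta_\kappa$ at $v$ and the spherical Hecke algebras outside $S\cup\{v\}$. It acts on the $U$-fixed vectors of both $L^2$-spaces. The data $\bs x$ and $\mfc$ define a character $\xi$ of $\mathcal A$. On either side, let $P$ be the projector onto the generalized $\xi$-eigenspace of the discrete part. The two sides of \eqref{eqspec} are $\tr(R(\wt f_S)P)$ and $\tr(R(f_S)P)$.

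Consider a family $(M,\Sigma)$ on either side. Call it \emph{distant} if no $\Ind(\Sigma\chi)$, with $\chi\in X_M$, has Satake parameter $\mfc_w$ for all $w\notin S$. The map from $X_M$ to the Satake parameters at any one place is finite. So for a distant family there is a finite set of places at which the image of $X_M$ is closed and misses $\mfc$. Hence some element of $\mathcal A$, symmetric in the variables at $v$, acts by zero on the family and has value $1$ at $\xi$. There are finitely many families, and the discrete parts are finite-dimensional. So we can find $z\in\mathcal A$ that kills all distant families and acts as $P$ on both discrete parts.

\begin{lemma}\label{lemmaconvex}
On a family that is not distant, the spectral radius of $\vartheta_\lambda$ is strictly smaller than $|\bs x^\lambda|$.
\end{lemma}

\begin{proof}
Let $\chi\in X_M$ give the parameter $\mfc$. It is not unitary, since $\mfc$ is not continuous. Let $y_0\in\mbr^r$ be the vector of logarithms of the absolute values of $\mfc(\Sigma_v)$, and let $y=y_0+h$ be the same vector for $\Sigma_v\chi_v$. Then $h$ is non-zero and constant on blocks.

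As $\Sigma_v$ is unitary, $-y_0$ is a permutation of $y_0$ within the blocks. As $\Pi_v$ is unitary, $-y$ is a permutation of $y$. Therefore $y_0-h$ is a permutation of $-y_0-h=-y$, and hence of $y$. So $y_0$ is the midpoint of two distinct permutations of $y$.

Let $\lambda'$ be a permutation of $\lambda$. Its entries are distinct, so exactly one permutation of $y$ maximizes the scalar product with $\lambda'$. The maximum is $\log|\bs x^\lambda|$. It follows that $\lambda'\cdot y_0<\log|\bs x^\lambda|$. The eigenvalues of $\vartheta_\lambda$ on the fibers of the family have absolute values of the form $\exp(\lambda'\cdot y_0)$. The fibers are finite-dimensional and vary continuously over a compact set, so the lemma follows.
\end{proof}

Choose $l$ with $(\vartheta_\lambda-\bs x^\lambda)^lP=0$ on both sides. Let $p_k(X)$ be the Taylor polynomial of degree $l$ of $(X/\bs x^\lambda)^{-k}$ at $\bs x^\lambda$. Its coefficients are polynomials in $k$. Put
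\[
z_k=z\;p_k(\vartheta_\lambda)\,(\vartheta_\lambda/\bs x^\lambda)^k\in\mathcal A.
\]
Then $z_k$ acts as $P$ on both discrete parts. By Lemma \ref{lemmaconvex}, its norm on the continuous parts is $O(\varrho^k)$ for some $\varrho<1$.

The element $z_k$ is a linear combination of finitely many terms $\vartheta_{k\lambda+\kappa}\otimes h$, where $\kappa$ and the spherical functions $h$ do not depend on $k$. For large $k$ we have $\vartheta_{k\lambda+\kappa}=\phi_{k\lambda+\kappa}$. By Theorem \ref{thmlocal}.(2) and Proposition \ref{propgeom}, there is an integer $C$ such that
\[
\tr\big(1_{\Omega_{Ck}}R(\wt f_S)z_k\big)=\tr\big(1_{\Omega_{Ck}}R(f_S)z_k\big)
\]
for all large $k$. The projection $1_{\Omega_{Ck}}$ has rank $O(k^{r-1})$. So the continuous parts contribute $O(k^{r-1}\varrho^k)$, which tends to $0$. The discrete parts tend to $\tr(R(\wt f_S)P)$ and $\tr(R(f_S)P)$, because $P$ has finite rank.
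\end{proof}

\section{The Langlands correspondence}

\subsection{Discrete parameters}

By (A3), a parameter of the form $\boxplus_{j=1}^N[\tau_j,s_j]$, with each $\tau_j$ unitary cuspidal, determines the pairs $(\tau_j,s_j)$.

\begin{proposition}\label{proparthur}
The parameter of every discrete representation of $\wt{G_r}(\mba)$ has the form $\boxplus_{j=1}^N[\tau_j,s_j]$. Every continuous parameter has this form with $N\geq2$.
\end{proposition}

\begin{proof}
We argue by induction on $r$. The second assertion follows from (A2), Lemma \ref{lemmablocks}.(1) and the induction hypothesis.

Let $\wt\pi$ be discrete, with a parameter that is not continuous. Apply Proposition \ref{propspec} to $\Pi=\wt\pi$, taking for $\wt f_S$ the idempotent of a small compact open subgroup. All terms on the left of \eqref{eqspec} are non-negative, and the term of $\wt\pi$ is positive by \S\ref{subsechecke}. So the sum on the right is not empty, and the parameter is some $[\tau,s]$.
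\end{proof}

\begin{proposition}\label{propmult}
Let $\pi=\Speh(\tau,s)$ be a discrete representation of $G_r(\mba)$ with central character $\omega$. The discrete spectrum of $\wt{G_r}(\mba)$ with central character $\wt\omega$ contains a representation with parameter $[\tau,s]$ if and only if $s(\tau)\mid s$. In that case the representation is unique, it has multiplicity one, and its component at each place $w$ is $\pm\pi_w^\flat$.
\end{proposition}

\begin{proof}
By Proposition \ref{proparthur}, the parameter $[\tau,s]$ is not continuous. So Proposition \ref{propspec} applies to $\Pi=\pi$, for any large $S$ and any $v\notin S$. By (A2) and (A3), only $\pi$ occurs on the right of \eqref{eqspec}. Put $m_0=\mult_{\bs x}(\pi_v)>0$. Theorem \ref{thmlocal}.(1) and linear independence of characters give
\begin{equation}\label{eqgroth}
\sum_{\wt\pi}m(\wt\pi)\,\mult_{\bs x}(\wt\pi_v)\,[\wt\pi_S]=m_0\bigotimes_{w\in S}\pi_w^\flat.
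\end{equation}
Given finitely many discrete representations $\wt\pi$ with parameter $[\tau,s]$, we can choose $S$ and $v$ so that all of them occur on the left with $\mult_{\bs x}(\wt\pi_v)=m_0$.

If $s(\tau)\nmid s$, then some $\pi_w^\flat$ is zero by Theorem \ref{thmlocal}.(3). So no such $\wt\pi$ exists.

If $s(\tau)\mid s$, then the right-hand side is non-zero, so some $\wt\pi$ exists. The left-hand side has non-negative coefficients. Hence each $\pi_w^\flat$ with $w\in S$ is a representation up to sign, and it is irreducible up to sign by Theorem \ref{thmlocal}.(3). So the right-hand side is $m_0$ times one irreducible representation. This gives uniqueness, multiplicity one, and the local components at the places of $S$. Any given place can be included in $S$.
\end{proof}

\subsection{Cuspidal parameters}

\begin{proposition}\label{propcusp}
The parameters of the genuine cuspidal representations with unitary central character, in all ranks, are exactly the $[\tau,s(\tau)]$. Every discrete representation with such a parameter is cuspidal.
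\end{proposition}

\begin{proof}
Let $\tau$ be unitary cuspidal, and put $s=s(\tau)$. By the definition of $s(\tau)$, the character $\omega_\tau^s$ is trivial on $\mu_n(\mba)$. So Proposition \ref{propmult} gives a discrete representation with parameter $[\tau,s]$.

Suppose that such a representation is not cuspidal. By (A1) and Lemma \ref{lemmablocks}.(1), we can write $[\tau,s]=\boxplus_{j=1}^k\mfc_j\nu^{a_j}$, with $k\geq2$, with $a_j$ real, and with each $\mfc_j$ a discrete parameter. By Proposition \ref{proparthur} and (A3), $\mfc_1$ is a sum of terms $[\tau,s']$. Two such terms would give either a repeated exponent, or two exponents that differ by a non-integer. Neither occurs in $[\tau,s]$. So $\mfc_1=[\tau,s']$ with $s'<s(\tau)$, which contradicts Proposition \ref{propmult}.

Conversely, let $\mfc=\boxplus_j[\tau_j,s_j]$ be a cuspidal parameter in rank $r_1$, with $s_1$ maximal. Let $s'=s(\tau_1)$ and $\mfc'=[\tau_1,s']$. We have just seen that $\mfc'$ is cuspidal, say in rank $r_2$. By Lemma \ref{lemmablocks}.(2) there is a cuspidal representation $\Sigma$ of the cover of $M=G_{r_1}\times G_{r_2}$ with parameter $(\mfc,\mfc')$. Let $\Sigma_z$ be its twist with parameter $(\mfc\nu^{zr_2/r},\mfc'\nu^{-zr_1/r})$, where $r=r_1+r_2$.

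Apply the global intertwining operator on $\Ind\Sigma_z$ to a section that is spherical outside a large set $S$ and is supported on the open cell at $S$. Evaluate the result at the identity. For a suitable section, the Gindikin--Karpelevich formula \cite[Proposition I.2.4]{KP84} shows that we get a fixed non-zero vector multiplied by
\[
\frac{L^S(z,\mfc\times\mfc'^\vee)}{L^S(z+1,\mfc\times\mfc'^\vee)}=\prod_j\prod_{a\in J_{s_j}}\prod_{b\in J_{s'}}\frac{L^S(z+a-b,\tau_j\times\tau_1^\vee)}{L^S(z+1+a-b,\tau_j\times\tau_1^\vee)}.
\]
At $z_0=(s_1+s')/2$, all arguments in the numerator are at least $1$, and all arguments in the denominator are at least $2$. One factor of the numerator is $L^S(z-z_0+1,\tau_1\times\tau_1^\vee)$. By (A3), the operator has a pole at $z_0>0$.

For a cuspidal representation of a maximal Levi subgroup, such a pole can occur only if $r_1=r_2$ and exchanging the blocks takes $\Sigma$ to an unramified twist of itself \cite[IV.3.11]{MW95}. Hence $\mfc=\mfc'\nu^{it}$ for some real $t$. This is $[\tau,s(\tau)]$ for $\tau=\tau_1\nu^{it}$.
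\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The parameter of a representation determines $\omega$. By Propositions \ref{propmult} and \ref{propcusp}, the cuspidal representations with central character $\wt\omega$ therefore correspond bijectively to the unitary cuspidal representations $\tau$ of the groups $\GL_m(\mba)$ with $m\,s(\tau)=r$ and $\omega_\tau^{s(\tau)}=\omega$. Proposition \ref{propmult} also gives the multiplicities and the local components.

The character $\omega_\tau$ has finite order. By \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{La}, such $\tau$ correspond bijectively to the irreducible $\sigma$, compatibly with the local Langlands correspondence at every place. Central characters correspond to determinants, so $s(\tau)=s(\sigma)$.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{corram}
Let $\wt\pi=\wt\pi(\sigma)$.
\begin{enumerate}
\item If $s(\sigma)=1$, then $\wt\pi_w$ is tempered at every place $w$. If $s(\sigma)>1$, then no spherical component of $\wt\pi$ is tempered. If $\gcd(n,r)=1$, the first case always holds.
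\item At a place $w$ where $\wt\omega$ is unramified, $\wt\pi_w$ is spherical if and only if $\sigma$ is unramified. In particular, if $\wt\omega$ is everywhere unramified, the everywhere unramified cuspidal representations correspond bijectively to the irreducible local systems of rank $r$ on the curve with determinant $\omega$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thmlocal}.(1) and (2), the spherical Hecke algebra has the same trace, up to sign, on $\wt\pi_w$ and on $\Speh(\tau_w,s(\sigma))$. This gives (2), and shows that Theorem \ref{thmmain}.(1) holds at every spherical place. For $s(\sigma)>1$, the Satake parameter at such a place is not unitary. For $s(\sigma)=1$, apply Theorem \ref{thmlocal}.(3). Finally, $s(\sigma)$ divides both $n$ and $r$.
\end{proof}

\begin{remark}
Take $\sigma$ to be a character $\chi$. Then $s(\chi)$ is the least common multiple of the orders of the $\chi_w$ on $\mu_n$, and $\wt\pi(\chi)$ is a cuspidal theta representation in rank $s(\chi)$. For $n=r=2$, these are the representations attached to the $\chi$ with $\chi_w(-1)=-1$ for some $w$.

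Since $s(\tau)$ always divides $n$, Proposition \ref{propmult} also attaches to every unitary cuspidal representation $\tau$ of $\GL_m(\mba)$ a discrete representation of the cover of $\GL_{nm}(\mba)$ with parameter $[\tau,n]$. It is cuspidal exactly when $s(\tau)=n$. Over function fields, this gives the existence of the representations predicted by Suzuki \cite{Su}.
\end{remark}

\begin{thebibliography}{BLZZ}

\bibitem[Ba02]{Ba02} A. I. Badulescu, \emph{Correspondance de Jacquet--Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'Ec. Norm. Sup\'er. 35 (2002).
\bibitem[Ba08]{Ba08} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).
\bibitem[BLS]{BLS} W. Banks, J. Levy, M. Sepanski, \emph{Block-compatible metaplectic cocycles}, J. Reine Angew. Math. 507 (1999).
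\bibitem[BD]{BD} J. Bernstein, P. Deligne, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[BDK]{BDK} J. Bernstein, P. Deligne, D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem[BK]{BK} C. Bushnell, P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
\bibitem[Da]{Das} R. Das, \emph{A Hecke algebra isomorphism over close local fields for metaplectic groups}, arXiv:2606.11920.
\bibitem[De]{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in the same volume as \cite{BD}.
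\bibitem[DKV]{DKV} P. Deligne, D. Kazhdan, M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in the same volume as \cite{BD}.
\bibitem[Fl]{Fl} Y. Flicker, \emph{Automorphic forms on covering groups of $\GL(2)$}, Invent. Math. 57 (1980).
\bibitem[FK86]{FK86} Y. Flicker, D. Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).
\bibitem[FK88]{FK88} Y. Flicker, D. Kazhdan, \emph{A simple trace formula}, J. Analyse Math. 50 (1988).
\bibitem[GGW]{GGW} W. T. Gan, F. Gao, M. Weissman, \emph{L-groups and the Langlands program for covering groups: a historical introduction}, Ast\'erisque 398 (2018).
\bibitem[GGK]{GGK} F. Gao, N. Gurevich, E. Karasiewicz, \emph{Genuine pro-$p$ Iwahori--Hecke algebras, Gelfand--Graev representations, and some applications}, arXiv:2204.13053.
\bibitem[HL]{HL} G. Henniart, B. Lemaire, \emph{Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique}, Ast\'erisque 386 (2017).
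\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).
\bibitem[KLZ]{KLZ} E. Kaplan, E. Lapid, J. Zou, \emph{Classification of irreducible representations of metaplectic covers of the general linear group over a non-archimedean local field}, arXiv:2206.14731.
\bibitem[Ka]{Ka} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).
\bibitem[KP84]{KP84} D. Kazhdan, S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[KP86]{KP86} D. Kazhdan, S. J. Patterson, \emph{Towards a generalized Shimura correspondence}, Adv. Math. 60 (1986).
\bibitem[KL]{KL} A. Kret, E. Lapid, \emph{Jacquet modules of ladder representations}, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem[LL]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
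\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem[LM]{LM} E. Lapid, A. M\'inguez, \emph{On a determinantal formula of Tadi\'c}, Amer. J. Math. 136 (2014).
\bibitem[Le]{Le} B. Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres-distributions de $\GL_N(F)$ o\`u $F$ est un corps local non-archim\'edien de caract\'eristique quelconque}, Compositio Math. 100 (1996).
\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).
\bibitem[Me]{Me} P. Mezo, \emph{Comparisons of general linear groups and their metaplectic coverings I}, Canad. J. Math. 54 (2002).
\bibitem[MW89]{MW89} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[MW95]{MW95} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
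\bibitem[Sa]{Sa} G. Savin, \emph{On unramified representations of covering groups}, J. Reine Angew. Math. 566 (2004).
\bibitem[Sh]{Sh} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
\bibitem[SD]{DS} M. Stein, R. K. Dennis, \emph{$K_2$ of radical ideals and semi-local rings revisited}, Lecture Notes in Math. 342, Springer, 1973.
\bibitem[Su]{Su} T. Suzuki, \emph{Distinguished representations of metaplectic groups}, Amer. J. Math. 120 (1998).
\bibitem[Ta]{Ta} S. Takeda, \emph{Metaplectic tensor products for automorphic representations of $\wt{\GL}(r)$}, Canad. J. Math. 68 (2016).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les int\'egrales orbitales tordues pour les groupes lin\'eaires: un lemme fondamental}, Canad. J. Math. 43 (1991).
\bibitem[Zh]{Zh} Y. Zhao, \emph{Spectral decomposition of genuine cusp forms over global function fields}, Compos. Math. 160 (2024); corrected version arXiv:2302.13023.
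\bibitem[Zo]{Z} J. Zou, \emph{Local metaplectic correspondence and applications}, Math. Z. 305 (2023).

\end{thebibliography}

\end{document}
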